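\documentclass[a4paper,11pt]{article}
\title{Deformations and Fourier-Mukai transforms\\ in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amscd}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\dL}{\mathbf{L}}
\newcommand{\dotimes}{\otimes^{\mathbf{L}}}
\newcommand{\lr}{\longrightarrow}
\newcommand{\pf}{\noindent\textit{Proof}. }
\newcommand{\eop}{$\quad$ q.e.d\par\medskip}
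\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
Toda showed that a Fourier-Mukai transform between smooth complex projective varieties extends to their first order non-commutative deformations. We prove this to all orders, for separated schemes of finite type over any field, and over any complete Noetherian local base, including bases of mixed characteristic. We then show that non-commutativity cannot be avoided. In every characteristic $p>0$ we construct derived equivalent smooth projective varieties $X$ and $Y$ such that $X$ lifts to characteristic zero, while $Y$ has no commutative lift to any Artin ring in which $p\neq 0$. This answers a question of Lieblich in the negative.
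\end{abstract}

\section{Introduction}

An equivalence of derived categories should identify the deformations of two varieties, once the word deformation is understood widely enough. Toda~\cite{To} made this precise to first order. For a smooth projective variety $X$ over $\CC$ and a class
$$u\in HT^2(X)=H^2(\oO_X)\oplus H^1(T_X)\oplus H^0(\wedge^2T_X),$$
he constructed a category $\Coh(X,u)$ of twisted modules over a non-commutative deformation of $\oO_X$. He then extended every Fourier-Mukai transform to the derived categories of these deformations.

Higher orders were treated in~\cite{BBP} for complex tori, and in~\cite{ABP} for complex manifolds when the kernel is a sheaf. For schemes, over a base which contains the ground field, an extension to all orders is essentially known through Hochschild complexes~\cite{Ke,LV}; see~\cite[Section 1.3]{ABP} and the references there. In mixed characteristic, Moore~\cite{Mo} and Kurama~\cite{Ku} compare the commutative and twisted deformations of smooth proper Fourier-Mukai partners under vanishing hypotheses. In particular, Kurama shows that if $H^0(Y,\wedge^2T_Y)=0$, then $Y$ lifts to every Artin ring to which a partner $X$ lifts. This is a partial answer to a question of Lieblich~\cite[Question 2.7]{AB}:

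\medskip
``Do Fourier-Mukai transforms preserve liftability to characteristic zero?''
\medskip

\noindent We have two goals.
\begin{itemize}
\item Extend Toda's theorem to all orders and to mixed characteristic, with no vanishing, smoothness or properness hypothesis.
\item Decide whether the non-commutative deformation of $Y$ produced from a commutative lift of $X$ can always be replaced by a commutative one.
\end{itemize}

Let $R$ be a complete Noetherian local ring with residue field $k$. For a $k$-scheme $X$, let $\Def_X(R)$ be the $2$-groupoid of twisted non-commutative deformations $\aA$ of $\oO_X$ over $R$. Let $D^b(\aA)$ be the derived category of $\aA$-modules with bounded coherent cohomology. Both are defined in Section~4. Our first result is the following.

\begin{thm}\label{main}
Let $\Phi\colon D^b(X)\to D^b(Y)$ be a Fourier-Mukai transform between separated schemes of finite type over $k$. There is an equivalence
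$$\phi_R\colon\Def_X(R)\lr\Def_Y(R),$$
natural in $R$, with the following property. If $\bB=\phi_R(\aA)$, then the kernel of $\Phi$ lifts to the kernel of an $R$-linear equivalence $\Phi^{\dag}$, which fits into a 2-commutative diagram
$$\begin{CD}
D^b(X) @>{i_{\ast}}>> D^b(\aA) @>{\dL i^{\ast}}>> D^{-}(X)\\
@V{\Phi}VV @VV{\Phi^{\dag}}V @VV{\Phi}V\\
D^b(Y) @>{i_{\ast}}>> D^b(\bB) @>{\dL i^{\ast}}>> D^{-}(Y).
\end{CD}$$
Given $\aA$, the pair formed by $\bB$ and the lifted kernel is unique.
\end{thm}

For $R=\CC[\varepsilon]/(\varepsilon^2)$ and smooth projective $X$, $Y$, uniqueness shows that $\phi_R$ induces Toda's map $\phi_T$.

One would like to conclude that $Y$ lifts as a scheme whenever $X$ does. Our principal new result is that this is false in every positive characteristic.

\begin{thm}\label{counter}
Let $p$ be any prime, $k=\overline{\FF}_p$, and let $W$ be the ring of Witt vectors of $k$. For each of the following statements there are smooth projective varieties $X$, $Y$ over $k$, related by a Fourier-Mukai transform, which satisfy it.

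(1) $X$ lifts to a smooth projective scheme over $W[\sqrt{-p}]$. If $Y$ lifts to a flat scheme over an Artin local ring $R$ with residue field $k$, then $p=0$ in $R$.

(2) $X$ lifts to a smooth projective scheme over $W$. There is no smooth proper lift of $Y$ over a Noetherian local domain of characteristic zero with residue field $k$.

In (1) the dimension is $p+1$ if $p\ge5$. In (2) the canonical bundles are trivial, and the dimension is $5$ if $p\equiv\pm2 \pmod 5$.
\end{thm}

By Theorem~\ref{main}, the variety $Y$ in (1) does lift to characteristic zero as a non-commutative space. The failure of commutative lifting is already visible over $W[\sqrt{-p}]/\mm^3$, where $\mm$ is the maximal ideal. For odd $p$ this is the lowest possible order, and the ramification in (1) is necessary (Remark~\ref{sharp}). We do not know whether liftability to the particular rings $W/p^n$, $n\ge3$, is a derived invariant.

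The proof of Theorem~\ref{main} lifts a complex without higher self-extensions and takes its endomorphism ring. This idea is due to Rickard~\cite{Ri}, and the use of local uniqueness for gluing follows~\cite{ABP}. The varieties of Theorem~\ref{counter} are free quotients in the style of Serre~\cite{Se1,Se2}. Petrov used quotients of the same kind to compare Hodge numbers of Fourier-Mukai partners~\cite[Appendix]{AdB}. The new point is to find an Abelian scheme with a group action which becomes a product only on the closed fiber, and to dualize one factor.

\section{Integral transforms and derived categories}

From now on $X$ and $Y$ are separated schemes of finite type over a field $k$. We regard derived categories as stable $\infty$-categories, and $2$-groupoids as spaces. We write $D(X)$ for the derived category of complexes with quasi-coherent cohomology. Its subcategories $D^b(X)$ and $D^-(X)$ consist of the bounded and the bounded above complexes with coherent cohomology.

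\begin{defi}
For $\pP\in D^b(X\times Y)$, put
$$\Phi=\dR p_{2\ast}(\pP\dotimes p_1^{\ast}(-))\colon D(X)\lr D(Y).$$
We call $\Phi$ a Fourier-Mukai transform with kernel $\pP$ if it is an equivalence and restricts to an equivalence $D^b(X)\to D^b(Y)$.
\end{defi}

For smooth projective varieties this is the usual notion, because $D(X)$ is then compactly generated by $D^b(X)$.

\begin{lem}\label{transpose}
If $\Phi$ is a Fourier-Mukai transform, then the functor $D(Y)\to D(X)$ defined by the same kernel is an equivalence.
\end{lem}
\pf By~\cite[Section 8]{Toe}, every colimit preserving $k$-linear functor between these categories has a kernel, unique up to isomorphism. So $\Phi^{-1}$ has a kernel, and its two convolutions with $\pP$ are the structure sheaves of the diagonals. This property is preserved when the factors are exchanged. \eop

All our examples come from the following theorem.

\begin{thm}[Mukai~\cite{Mu}]\label{mukai}
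Let $X$ and $Y$ be dual Abelian schemes over a smooth projective variety $S$. Then the Poincar\'e bundle on $X\times_SY$ is the kernel of a Fourier-Mukai transform.
\end{thm}

Next we recall derived completion. Let $(R,\mm)$ be a complete Noetherian local ring with residue field $k$, and put $R_n=R/\mm^n$. Choose generators $t_1,\dots,t_r$ of $\mm$. Let $K_n$ be the Koszul complex on $t_1^n,\dots,t_r^n$, and put $K=K_1$. A complex $M$ of sheaves of $R$-modules on $X$ is \emph{complete} if $M\to\dR\varprojlim K_n\otimes_RM$ is an isomorphism.

For every open $U\subset X$, the functor $\dR\Gamma(U,-)$ commutes with limits and colimits and has cohomological dimension at most $\dim X$. Hence completion has finite cohomological amplitude. Moreover, the facts below follow from the corresponding facts for complexes of $R$-modules~\cite[More on Algebra]{St}.
\begin{itemize}
\item[(C1)] Completeness is a local property. It is preserved by cones, limits, derived direct images and $\dR\Hom(F,-)$.
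\item[(C2)] If $M$ is complete and $K\otimes_RM$ is bounded (resp.\ zero), then so is $M$.
\item[(C3)] The functor $M\mapsto(M_n)_n$, where $M_n=R_n\dotimes_RM$, is an equivalence from bounded above complete complexes to compatible systems with $M_1$ bounded above. Its inverse is $\dR\varprojlim$.
\end{itemize}
If $R$ is Artinian, every $M$ is a finite extension of copies of $k\dotimes_RM$. In particular a morphism is invertible if its reduction is. We refer to this as Nakayama's lemma.

\section{Non-commutative lifts of affine schemes}

In this section $R$ is Artinian and $U$ is an affine scheme of finite type over $k$. A \emph{lift} of $\oO(U)$ is a flat associative $R$-algebra $A$ with an isomorphism $A/\mm A\cong\oO(U)$. Lifts $\aA$ of the sheaf $\oO_U$ are defined in the same way. We write $D(A)$ for the derived category of left $A$-modules. We write $D(\aA)$ for the category of complexes $F$ of left $\aA$-modules with $k\dotimes_RF\in D(U)$. The next lemma is standard; compare~\cite[Section 3]{To}.

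\begin{lem}\label{affine}
(1) The functor $\aA\mapsto A=\aA(U)$ is an equivalence from lifts of $\oO_U$ to lifts of $\oO(U)$.

(2) The functor $\dR\Gamma(U,-)\colon D(\aA)\to D(A)$ is an equivalence.
\end{lem}
\pf (1) For a finite $R$-module $N$, the sheaf $N\otimes_R\aA$ is a finite extension of copies of $\oO_U$, so it is acyclic. Hence $N\mapsto\Gamma(U,N\otimes_R\aA)$ is exact, and $A$ is a lift of $\oO(U)$.

Conversely, let $A$ be a lift and $a\in A$. The operator $[a,-]$ is nilpotent, so the powers of $a$ form a two-sided denominator set. The localization $A[a^{-1}]$ is flat over $A$, and it lifts the ring of functions on the principal open set defined by $a$. An element of this ring is invertible if its reduction is. By the universal property of localization, these rings therefore form a presheaf on principal open sets. It is a finite extension of copies of $\oO_U$, so it is a sheaf. The two constructions are mutually inverse by Nakayama's lemma.

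(2) Both $\dR\Gamma(U,-)$ and its left adjoint $\aA\dotimes_A(-)$ commute with $k\dotimes_R(-)$. The unit and counit are invertible after reduction, hence invertible. \eop

Let $\Alg_U(R)$ be the groupoid of lifts of $\oO(U)$, whose morphisms are the isomorphisms reducing to the identity. We enlarge it to a $2$-groupoid $\Def_U(R)$. For $g,g'\colon A\to A'$, a $2$-morphism from $g$ to $g'$ is an element $c\in1+\mm A'$ with $g'=cg(-)c^{-1}$. The map
\begin{equation}\label{forget}
\Alg_U(R)\lr\Def_U(R)
\end{equation}
is surjective on components. Its homotopy fiber over $A$ is the classifying space $B(1+\mm A)$.

\section{Formal deformations of $\Coh(X)$}

We use algebroid stacks, as in~\cite{Ko,KS}. An $R$-linear algebroid is a stack of $R$-linear categories which locally has an object, and in which any two objects are locally isomorphic. It is thus locally given by a sheaf of $R$-algebras. Modules over it are twisted modules over these sheaves.

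\begin{defi}
For Artinian $R$, let $\Def_X(R)$ be the $2$-groupoid of $R$-linear algebroids on $X$ whose local algebras are flat over $R$, together with an equivalence of the reduction modulo $\mm$ with $\oO_X$. For general $R$, put $\Def_X(R)=\varprojlim\Def_X(R_n)$.
\end{defi}

For Artinian $R$, the objects which lift the distinguished object of the reduction form a gerbe. Its automorphism groups $1+\mm\aA$ have a central filtration with quotients $\oO_X$. On an affine open set $U$ we have $H^1(\oO_U)=H^2(\oO_U)=0$. So the gerbe has a section over $U$, unique up to isomorphism, and the definition agrees with that of Section~3.

For the same reason an object of $\Def_X(R)$, for general $R$, is represented on each affine open set by a tower of sheaves of algebras $\aA_n$. We identify the object with the algebroid $\aA=\varprojlim\aA_n$. The categories $\Coh(X,u)$ of~\cite{To} are the categories of coherent modules over such algebroids, with $R=\CC[\varepsilon]/(\varepsilon^2)$.

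We write $i_{\ast}$ for restriction of scalars from $\oO_X$ to $\aA$, and $\dL i^{\ast}=k\dotimes_R(-)$ for its left adjoint. Let $D^b(\aA)$ consist of the complexes of $\aA$-modules with bounded coherent cohomology. Let $D_0(\aA)$ be the triangulated subcategory generated by $i_{\ast}D^b(X)$. For Artinian $R$ we define $D(\aA)$ as in Section~3. The following criterion is modeled on the case $R=\CC[[\hbar]]$ in~\cite[Chapter 1]{KS}.

\begin{lem}\label{coh}
(1) The local algebras of $\aA$ are coherent, and every coherent module locally has a resolution by free modules of finite rank.

(2) A complex $M$ of $\aA$-modules lies in $D^b(\aA)$ if and only if it is complete and $K\otimes_RM\in D_0(\aA)$.
\end{lem}
\pf (1) For affine $U$, the ring $A=\varprojlim\aA_n(U)$ is $\mm$-adically complete and flat over $R$, with $A/\mm^nA=\aA_n(U)$. Its associated graded ring is $\mathrm{gr}(R)\otimes_k\oO(U)$, so $A$ is Noetherian on both sides. The ideal $\mm A$ is generated by central elements, so the Artin-Rees lemma and the local criterion of flatness apply. They show that $\aA(U')$ is flat over $A$ for every affine $U'\subset U$. Hence $\aA\otimes_A(-)$ is exact. Every finitely presented $\aA$-module is locally induced from a finite module over such a ring $A$, and (1) follows.

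(2) Let $M\in D^b(\aA)$. The sheaf $\aA=\dR\varprojlim\aA_n$ is complete, and completion has finite amplitude. So $M$ is complete by (1). The cohomology of $K\otimes_RM$ is coherent and killed by $\mm$, so this complex lies in $D_0(\aA)$.

Conversely, assume the two conditions. Then $M$ is bounded by (C2). The complex $M_1$ is a direct summand of $k\dotimes_RK\otimes_RM$, so it lies in $D^-(X)$.

Now let $N$ be any bounded above complete complex such that $N_1\in D^-(X)$ lies in degrees $\le d$. For affine $U$, each $\dR\Gamma(U,N_n)$ lies in degrees $\le d$, and the transition maps are onto on $H^d$. By (C3), $N$ lies in degrees $\le d$, and $H^d(U,N)\to H^d(U,N_1)$ is onto. Hence there is a map $\aA|_U^{\oplus s}[-d]\to N|_U$ whose cone satisfies the same hypothesis with $d-1$ in place of $d$. Iterating, we approximate $M|_U$ in any given range of degrees by a finite complex of finite free modules. So $M$ has coherent cohomology. \eop

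Take $\aA\in\Def_X(R)$ and $\bB\in\Def_Y(R)$. By Lemma~\ref{affine}, the algebras $\aA_n(U)^{op}\otimes_{R_n}\bB_n(V)$, for affine $U$ and $V$, define an object $\aA^{op}\boxtimes\bB$ of $\Def_{X\times Y}(R)$. A \emph{lift} of $\pP\in D^b(X\times Y)$ is an object $\pP^{\dag}\in D^b(\aA^{op}\boxtimes\bB)$ with an isomorphism $\dL i^{\ast}\pP^{\dag}\cong\pP$.

For Artinian $R$, any complex with reduction $\pP$ automatically has bounded coherent cohomology. For general $R$, a lift is the same as a compatible system of lifts over the $R_n$, by (C3) and Lemma~\ref{coh}. A lift defines an $R$-linear functor
$$\Phi^{\dag}(F)=\dR p_{2\ast}\bigl(\pP^{\dag}\dotimes_{p_1^{-1}\aA}p_1^{-1}F\bigr)$$
from complexes of $\aA$-modules to complexes of $\bB$-modules. The precise form of Theorem~\ref{main} is as follows.

\begin{thm}\label{mt}
Let $\pP$ be the kernel of a Fourier-Mukai transform $\Phi$. Then the projections from the space of triples $(\aA,\bB,\pP^{\dag})$ to $\Def_X(R)$ and to $\Def_Y(R)$ are both equivalences. For every triple, $\Phi^{\dag}$ restricts to an equivalence $D^b(\aA)\to D^b(\bB)$, and
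\begin{equation}\label{comm}
\Phi^{\dag}\circ i_{\ast}\cong i_{\ast}\circ\Phi,\qquad
\dL i^{\ast}\circ\Phi^{\dag}\cong\Phi\circ\dL i^{\ast}.
\end{equation}
\end{thm}

\section{Endomorphism rings and FM-transforms}

In this section $R$ is Artinian and $\bB\in\Def_Y(R)$ is fixed. Let $M_0\in D(Y)$ be bounded above, and assume that
\begin{equation}\label{rigid}
\Ext^j(M_0,M_0)=0\qquad(j\neq0).
\end{equation}
Let $\fL$ be the space of objects $M\in D(\bB)$ equipped with an isomorphism $\dL i^{\ast}M\cong M_0$.

\begin{lem}\label{exist}
The space $\fL$ is non-empty.
\end{lem}
\pf We use the patching argument of~\cite[Section 16.2]{SAG}, with induction on the length of $R$. Choose an ideal $I\subset\mm$ of length one, and put $R'=R/I$. This square zero extension is classified by a derivation~\cite[Section 7.4.1]{HA}. Thus there is a homotopy pull-back of commutative ring spectra
$$R\simeq R'\times_Sk,\qquad S=k\oplus I[1],$$
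in which $k\to S$ is the zero section. For an $R$-algebra $T$, let $\nN_T$ be the category of $T$-modules in the derived category of all $\bB$-modules. By flatness, $\nN_{R'}$ and $\nN_k$ are the derived categories of modules over $R'\otimes_R\bB$ and $\oO_Y$.

We claim that
$$\nN_R\lr\nN_{R'}\times_{\nN_S}\nN_k$$
is an equivalence on bounded above objects. Its right adjoint sends a triple $(N',N_S,N_0)$ to $N'\times_{N_S}N_0$. The unit is invertible because $R\simeq R'\times_Sk$. It therefore suffices to show that the right adjoint kills no non-zero bounded above triple.

Suppose that it kills one, so that $N'\oplus N_0\to N_S$ is invertible. Let $d$ be the top degree in which $N'\oplus N_0$ has cohomology. Since $H^0(S)=k$, we have
$$H^d(N')/\mm H^d(N')\cong H^d(N_S)\cong H^d(N_0).$$
The second isomorphism forces $H^d(N')=0$, and then the first forces $H^d(N_0)=0$. This contradiction proves the claim.

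By induction, $M_0$ has a lift $M'$ over $R'$. Regarded in $\nN_k$, the object $M_S=S\dotimes_{R'}M'$ sits in a triangle
$$M_0[1]\lr M_S\lr M_0\lr M_0[2].$$
The last map vanishes by (\ref{rigid}), so there is a section $M_0\to M_S$. The induced map $S\otimes_kM_0\to M_S$ is invertible after applying $k\dotimes_S(-)$, hence invertible. The claim now patches $M'$ and $M_0$ to a lift over $R$. \eop

\begin{lem}\label{end}
For $M\in\fL$, the complex $\dR\Hom(M,M)$ is a flat $R$-algebra in degree zero, with reduction $\End(M_0)$. Moreover $\fL\simeq B(1+\mm\End(M))$.
\end{lem}
\pf Take $M,M'\in\fL$. For a finite $R$-module $N$, put
$$h(N)=\dR\Hom(M,N\dotimes_RM').$$
By adjunction $h(k)=\dR\Hom(M_0,M_0)$, which lies in degree zero. By induction on the length of $N$, so does $h(N)$. Thus $h$ is an exact $R$-linear functor on finite modules. It follows that $h(N)=N\otimes_Rh(R)$ and that $h(R)$ is flat. For $M'=M$ this is the first assertion.

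In general, the identity of $M_0$ lifts to a map $M\to M'$, which is invertible by Nakayama's lemma. So $\fL$ is connected. Its loop space at $M$ is the fiber of $\End(M)\to\End(M_0)$ over the identity. \eop

Now let $\pP$ be the kernel of a Fourier-Mukai transform $\Phi$. For an open set $U\subset X$, let $\fS(U)$ be the space of pairs consisting of $\aA\in\Def_U(R)$ and a lift of $\pP|_{U\times Y}$ to $\aA^{op}\boxtimes\bB$.

\begin{prop}\label{local}
If $U$ is affine, then $\fS(U)$ is contractible.
\end{prop}
\pf Let $j\colon U\to X$ be the inclusion, and put
$$M_0=\Phi(j_{\ast}\oO_U)=\dR p_{2\ast}(\pP|_{U\times Y}).$$
This is a bounded complex. Since $j_{\ast}$ and $\Phi$ are fully faithful, the action of $\oO(U)$ induces an isomorphism
\begin{equation}\label{action}
\oO(U)\stackrel{\sim}{\lr}\dR\Hom(M_0,M_0).
\end{equation}
Hence Lemmas~\ref{exist} and~\ref{end} apply to $M_0$.

Let $\fT$ be the pull-back of $\fS(U)$ along (\ref{forget}). For $A\in\Alg_U(R)$, the category $D(\aA^{op}\boxtimes\bB)$ is the category of right $A$-modules in $D(\bB)$. Indeed, this is Lemma~\ref{affine} when $Y$ is affine, and both sides satisfy descent in $Y$. Forgetting the action of $A$ gives a map $\fT\to\fL$.

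This map is an equivalence. To see it, fix $M\in\fL$. A right action of $A$ on $M$ is the same as an $R$-algebra map $A^{op}\to\dR\Hom(M,M)$, by~\cite[Section 4.7.1]{HA}. Both algebras are discrete. A point of the fiber over $M$ is therefore a lift $A$ together with a homomorphism $A^{op}\to\End(M)$ which reduces to (\ref{action}). Such a homomorphism is invertible, by Lemma~\ref{end} and Nakayama's lemma. So the fiber is contractible, and is represented by $A=\End(M)^{op}$.

On the other hand, $\fT\to\fS(U)$ is surjective on components, with homotopy fiber $B(1+\mm A)$. The $2$-morphism given by $c\in1+\mm A$ acts on a module as multiplication by $c$. Hence the composite
$$B(1+\mm A)\lr\fT\stackrel{\sim}{\lr}\fL\simeq B(1+\mm\End(M))$$
is bijective on fundamental groups, and so it is an equivalence. The long exact homotopy sequence shows that $\fS(U)$ is contractible. \eop

The only property of $\Phi$ used here is that it is fully faithful on $D(X)$.

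\section{Proof of the extension theorem}

We prove Theorem~\ref{mt} in two steps.

\begin{lem}\label{triples}
Both projections in Theorem~\ref{mt} are equivalences.
\end{lem}
\pf Let $R$ be Artinian. The fiber of the projection to $\Def_Y(R)$ over $\bB$ is $\fS(X)$. Algebroids and their derived categories satisfy Zariski descent, so $\fS$ is a sheaf of spaces. Choose a finite affine cover of $X$. All its intersections are affine, since $X$ is separated. By Proposition~\ref{local}, $\fS(X)$ is a limit of contractible spaces, hence contractible.

By Lemma~\ref{transpose}, the same argument applies with $X$ and $Y$ exchanged and the algebroids replaced by their opposites. This treats the other projection. For general $R$, take the limit over the $R_n$. \eop

\noindent\textit{Proof of Theorem~\ref{mt}}. Fix a triple $(\aA,\bB,\pP^{\dag})$. We have
$$\pP^{\dag}\dotimes_{p_1^{-1}\aA}p_1^{-1}\oO_X\cong k\dotimes_R\pP^{\dag}\cong\pP,$$
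and $\dR p_{2\ast}$ commutes with $k\dotimes_R(-)$. This gives (\ref{comm}), compatibly with the adjunctions between $\dL i^{\ast}$ and $i_{\ast}$. In particular $\Phi^{\dag}$ maps $D_0(\aA)$ into $D_0(\bB)$.

Take $F\in D^b(\aA)$. By Lemma~\ref{coh}(1), the complex $\pP^{\dag}\dotimes p_1^{-1}F$ is locally approximated, down to any degree, by finite extensions of shifts of $\pP^{\dag}$. Hence it is complete, and so is $\Phi^{\dag}(F)$. Also $K\otimes_R\Phi^{\dag}(F)=\Phi^{\dag}(K\otimes_RF)$ lies in $D_0(\bB)$. Thus $\Phi^{\dag}(F)\in D^b(\bB)$ by Lemma~\ref{coh}(2).

Next consider the map
$$\dR\Hom(F,F')\lr\dR\Hom(\Phi^{\dag}F,\Phi^{\dag}F').$$
For $F'=i_{\ast}F_0$, adjunction and (\ref{comm}) identify it with the map induced by $\Phi$ on $\dR\Hom(\dL i^{\ast}F,F_0)$. So it is invertible for all $F'\in D_0(\aA)$. For $F'\in D^b(\aA)$, it is a map of complete complexes which becomes invertible after tensoring with $K$. By (C2), $\Phi^{\dag}$ is fully faithful. Its image contains $i_{\ast}D^b(Y)$, so it induces an equivalence $D_0(\aA)\to D_0(\bB)$.

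Finally take $G\in D^b(\bB)$. There is a tower $(F_n)$ in $D_0(\aA)$ whose image is the tower $(K_n\otimes_RG)$. Put $F=\dR\varprojlim F_n$, which is complete. The $t_i$ act null-homotopically on $K$, so $K\to(K\otimes_RK_n)_n$ is an isomorphism of pro-objects. By the equivalence just proved, the tower $(K\otimes_RF_n)_n$ is therefore pro-isomorphic to the constant tower $F_1$. Hence $K\otimes_RF\cong F_1$, and $F\in D^b(\aA)$ by Lemma~\ref{coh}. The natural map
$$\Phi^{\dag}(F)\lr\dR\varprojlim K_n\otimes_RG=G$$
is invertible after tensoring with $K$, so it is invertible. \eop

\section{Examples}

\subsection*{Commutative lifts}

We begin with two cases in which Theorem~\ref{main} does produce a commutative lift. For smooth proper varieties they are contained in~\cite{Mo,Ku}.

\begin{prop}\label{positive}
Let $X$ and $Y$ be related by a Fourier-Mukai transform, and suppose that $X$ lifts to a flat scheme over an Artin ring $R$. Then so does $Y$ in each of the following cases.

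(a) $\mm^2=0$ and $\mathrm{char}\,k\neq2$.

(b) $\Hom(\wedge^2\Omega_Y,\oO_Y)=0$.
\end{prop}
\pf Theorem~\ref{main} gives an object $\bB\in\Def_Y(R)$. Its local algebras are related by isomorphisms which satisfy the cocycle condition up to conjugation by $1+\mm\bB$.

In case (a) these conjugations are trivial, so the local algebras glue. The product $x\circ y=(xy+yx)/2$ is commutative. Its associator is $[y,[x,z]]/4$, which lies in $\mm^2\bB=0$.

In case (b), suppose that the local algebras are commutative modulo an ideal $I\subset\mm$ of length one. The commutator then defines a global alternating biderivation of $\oO_Y$ with values in $I\otimes_k\oO_Y$, which must vanish. By induction the local algebras are commutative, and so they glue. \eop

\subsection*{Abelian varieties with group actions}

For the rest of the paper, $k=\overline{\FF}_p$ and $V=W[\sqrt{-p}]$. Let $G$ be a finite group. When $G$ acts on an Abelian variety $B$ by group automorphisms, we let it act on the dual $\hat B$ by inverse transposes. A $G$-invariant polarization always exists, and gives an equivariant isogeny $B\to\hat B$.

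Suppose that $G$ acts on Abelian varieties $B_1$, $B_2$, and acts freely on a smooth projective variety $Z$. Put
\begin{equation}\label{XY}
X=(B_1\times B_2\times Z)/G,\qquad Y=(B_1\times\hat B_2\times Z)/G.
\end{equation}
These are smooth projective varieties, and they are dual Abelian schemes over $(B_1\times Z)/G$. By Theorem~\ref{mukai}, they are related by a Fourier-Mukai transform.

We build $B_1$ and $B_2$ from one elliptic curve. Let $\fo$ be the ring of integers of $\QQ(\sqrt{-p})$, and put $\Pi=\sqrt{-p}\in\fo$. Let $E$ be the reduction to $k$ of an elliptic curve with complex multiplication by $\fo$. We use the following classical facts.
\begin{itemize}
\item The curve $E$ is supersingular, and $\fO=\End(E)$ is a maximal order in the quaternion algebra $H$ over $\QQ$ ramified exactly at $p$ and $\infty$.
\item We have $\fO_p=\ZZ_{p^2}\oplus\ZZ_{p^2}\Pi$, where $\ZZ_{p^2}=W(\FF_{p^2})$. Conjugation by $\Pi$ induces the Frobenius $\sigma$ of $\ZZ_{p^2}$.
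\item The ring $\fO$ acts on $\Lie(E)$ through a homomorphism $\chi\colon\fO\to\fO/\fO\Pi\cong\FF_{p^2}\subset k$. The composite of $\chi$ with quaternionic conjugation is $\bar\chi=\chi^p$.
\item The curve $E$, with its action of $\fo$, lifts to an elliptic curve $\widetilde E$ over $V$. This follows from the canonical lifting of its formal group~\cite{Gr} and the Serre-Tate theorem.
\end{itemize}

By a \emph{$G$-lattice} we mean a finitely generated torsion free right $\fO$-module $\Lambda$ with an $\fO$-linear left action of $G$. It is projective over both $\fO$ and $\fo$. Serre's tensor construction gives an Abelian variety $B_{\Lambda}=\Lambda\otimes_{\fO}E$ with an action of $G$. Define representations of $G$ by
$$L_{\Lambda}=\Lambda\otimes_{\fO,\chi}k,\qquad\bar L_{\Lambda}=\Lambda\otimes_{\fO,\bar\chi}k.$$
They are defined over $\FF_{p^2}$, and each is the Frobenius twist of the other. The dual of $B_\Lambda$ is attached to $\Hom_{\fO}(\Lambda,\fO)$, made into a right module by the Rosati involution. This involution is quaternionic conjugation, so
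\begin{equation}\label{lie}
\Lie(B_{\Lambda})=L_{\Lambda},\qquad\Lie(\hat B_{\Lambda})=\bar L_{\Lambda}^{\ast}.
\end{equation}

The next lemma provides a liftable product. It is suggested by the double points of Drinfeld's space of special formal modules~\cite{Dr}.

\begin{lem}\label{product}
For every $G$-lattice $\Lambda$ there is a $G$-lattice $\Lambda'$ with the following properties.

(1) The product $B_{\Lambda}\times B_{\Lambda'}$ lifts, with its $G$-action, to a projective Abelian scheme over $V$.

(2) $\Lie(B_{\Lambda}\times\hat B_{\Lambda'})\cong L_{\Lambda}\oplus L_{\Lambda}^{\ast}$.

(3) Every element of $\ZZ[G]$ which kills $\Lambda$ acts by zero on $B_{\Lambda}\times\hat B_{\Lambda'}$.
\end{lem}
\pf We first show that the multiplication map $\fO\otimes_{\fo}\fO\to\fO$ splits as a map of $\fO$-bimodules. We need an element $e$ which commutes with $\fO$ and maps to $1$. The images of the elements commuting with $\fO$ form an ideal of $\ZZ$, whose formation commutes with completion. So it suffices to find $e$ over each $\ZZ_{\ell}$.

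For $\ell\neq p$, the ring $\fO_{\ell}$ is a matrix algebra, and we take $e=\sum_ie_{i1}\otimes e_{1i}$. For $\ell=p$, let $e=\sum x_i\otimes y_i$ be the image of the separability idempotent of $\ZZ_{p^2}$ over $\ZZ_p$. That idempotent commutes with $\ZZ_{p^2}$ and is fixed by $\sigma\otimes\sigma$. Since $\Pi\in\fo$, we also have
$$\Pi e=\sum\sigma(x_i)\otimes\Pi y_i=\sum\sigma(x_i)\otimes\sigma(y_i)\Pi=e\Pi.$$

Thus $\fO\otimes_{\fo}\fO\cong\fO\oplus J$ for a bimodule $J$. Put $\Lambda'=\Lambda\otimes_{\fO}J$. The Abelian scheme $\Lambda\otimes_{\fo}\widetilde E$ is a direct factor of a power of $\widetilde E$, so it is projective. It carries an action of $G$, and its closed fiber is
$$\Lambda\otimes_{\fo}E=(\Lambda\otimes_{\fo}\fO)\otimes_{\fO}E\cong B_{\Lambda}\times B_{\Lambda'}.$$
This proves (1). The Lie algebra of the closed fiber is
$$\Lambda\otimes_{\fo}k=(\Lambda/\Lambda\Pi)\otimes_{\FF_p}k=L_{\Lambda}\oplus\bar L_{\Lambda}.$$
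Hence $L_{\Lambda'}\cong\bar L_{\Lambda}$ by the Krull-Schmidt theorem, and (2) follows from (\ref{lie}). An element which kills $\Lambda$ also kills $\Lambda'$. Since $\hat B_{\Lambda'}$ is equivariantly isogenous to $B_{\Lambda'}$, this gives (3). \eop

\subsection*{A partner with no lift}

We now choose $\Lambda$ so that the Lie algebra in Lemma~\ref{product}(2) cannot be lifted.

\begin{lem}\label{lattice}
For every $p$ there are a finite group $G$ and a $G$-lattice $\Lambda$ with the following property. Let $\Gamma$ be the image of $\ZZ[G]$ in $\End(\Lambda)$, and let $R$ be an Artin local ring with residue field $k$. Suppose that $\Gamma$ acts $R$-linearly on a free $R$-module $M$, and that $M/\mm M\cong L_{\Lambda}\oplus L_{\Lambda}^{\ast}$ as representations of $G$. Then $p=0$ in $R$.
\end{lem}
\pf Note that $R$ is a $W$-algebra, and that $\Gamma\otimes\ZZ_p$ acts on $M$. We write $L=L_\Lambda$.

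\medskip
\noindent\textit{The case $p\ge5$}. Let $a$ be a primitive $p$-th root of unity, and let $r$ generate $(\ZZ/p)^{\times}$. Consider the cyclic algebra generated by $\QQ(a)$ and an element $b$, with
$$bab^{-1}=a^r,\qquad b^{p-1}=-1.$$
It splits at every prime $\ell\neq p$, because $\QQ(a)$ is unramified at $\ell$ and $-1$ is a unit. Its invariant at $\infty$ is $1/2$, because $-1$ is not a norm from $\CC$. So its invariant at $p$ is $1/2$, and it is isomorphic to $M_n(H)$ with $n=(p-1)/2$. Let $G$ be the finite group generated by $a$ and $b$, and let $\Lambda$ be a $G$-lattice spanning $H^n$.

The ring $\ZZ_p[a]$ has a uniformizer $\varpi$ with $\varpi^{p-1}=-p$. We have $b\varpi b^{-1}=\omega\varpi$, where $\omega\in\ZZ_p$ is a primitive $(p-1)$-th root of unity. Thus $\varpi$ sends the $\lambda$-eigenspace of $b$ to the $\omega\lambda$-eigenspace. Multiplication by $\omega$ permutes the $p-1$ roots of $x^{p-1}+1$ cyclically.

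The element $\varpi$ does not kill $L$. Otherwise $\varpi\Lambda_p\subset\Lambda_p\Pi$, and then
$$\varpi^2\Lambda_p\subset p\Lambda_p=\varpi^{p-1}\Lambda_p,$$
which is impossible since $p-1>2$. Hence $b$ has two eigenvalues of the form $\lambda$ and $\omega\lambda$ on $L$.

Choose $\mu\in k$ with $\mu^2=\omega$. Then $\mu$ and $\mu^{-1}$ are roots of $x^{p-1}+1$. Replacing $\Lambda$ by the $G$-lattice $(1-a)\Lambda$ replaces $\Lambda_p$ by $\varpi\Lambda_p$, so it multiplies the eigenvalues on $L$ by $\omega$. We may therefore arrange that $\lambda=\mu^{-1}$ and $\omega\lambda=\mu$. Then $\mu$ occurs both in $L$ and in $L^{\ast}$. Since $\dim(L\oplus L^{\ast})=p-1$, some root of $x^{p-1}+1$ does not occur in $L\oplus L^{\ast}$.

The polynomial $x^{p-1}+1$ splits over $W$, and its roots are distinct modulo $p$. So $M$ is the direct sum of $p-1$ eigenspaces of $b$, and one of them is zero. As $\varpi$ moves cyclically through these eigenspaces, $\varpi^{p-1}=-p$ kills $M$. Since $M$ is free and non-zero, $p=0$ in $R$.

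\medskip
\noindent\textit{The case $p\le3$}. Here $\fO$ is spanned by the finite group $\fO^{\times}$. Indeed, for $p=2$ it is the Hurwitz order, and for $p=3$ it is generated by two units of orders $3$ and $4$. Let $\zeta$ be a root of unity of order $c$, where $c=7$ for $p=2$ and $c=8$ for $p=3$. Then $-1$ is not a power of $p$ modulo $c$. So a prime $\fq$ of $\ZZ[\zeta]$ above $p$ differs from its complex conjugate $\bar\fq$. Let $G=\langle\zeta\rangle\times\fO^{\times}$ act by left multiplication on
$$\Lambda=\bar\fq\otimes\fO+\ZZ[\zeta]\otimes\fO\Pi\ \subset\ \ZZ[\zeta]\otimes\fO.$$
The completions of $\Lambda$ at $\fq$ and $\bar\fq$ are $\ZZ[\zeta]_{\fq}\otimes\fO$ and $\ZZ[\zeta]_{\bar\fq}\otimes\fO\Pi$.

Let $\eta\in k$ be the image of $\zeta$ under a homomorphism $\ZZ[\zeta]\to k$ with kernel $\fq$. The group $\fO^{\times}$ acts by $\chi$ on the $\eta$-eigenspace of $\zeta$ in $L$, and by $\bar\chi$ on the $\eta^{-1}$-eigenspace. Units have reduced norm one, so $\bar\chi=\chi^{-1}$ on $\fO^{\times}$. Therefore $\fO^{\times}$ acts by $\chi$ on the whole $\eta$-eigenspace of $L\oplus L^{\ast}$.

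Let $M_{\eta}$ be the corresponding summand of $M$. It is a non-zero free $R$-module with an action of $\fO\subset\Gamma$, and $\fO$ acts by $\chi$ on its reduction. Hence one of the two eigenspaces of $\ZZ_{p^2}$ in $M_{\eta}$ is zero. Since $\Pi$ maps each of them to the other, it kills $M_{\eta}$. So $p=-\Pi^2$ vanishes in $R$. \eop

\noindent\textit{Proof of Theorem~\ref{counter}(1)}. Take $G$ and $\Lambda$ from Lemma~\ref{lattice}, and $\Lambda'$ from Lemma~\ref{product}. The locus in $\mathbb{P}(k[G]^{\oplus3})$ where $G$ does not act freely has codimension at least three. Serre's construction~\cite[Proposition 15]{Se1} therefore gives a smooth complete intersection surface $Z$ in this space, cut out by $G$-invariant forms, on which $G$ acts freely. It is connected, and $H^1(Z,\oO_Z)=0$.

Since $G$ permutes the monomials, the equations of $Z$ lift to invariant forms over $V$. These define a smooth projective lift $\widetilde Z$ with a free action of $G$. Define $X$ and $Y$ by (\ref{XY}), with $B_1=B_{\Lambda}$ and $B_2=B_{\Lambda'}$. For $p\ge5$ their dimension is $2n+2=p+1$. The scheme
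$$\bigl((\Lambda\otimes_{\fo}\widetilde E)\times_V\widetilde Z\bigr)/G$$
is a smooth projective lift of $X$ over $V$.

Now let $\widetilde Y$ be a flat lift of $Y$ over an Artin ring $R$. Put $A=B_{\Lambda}\times\hat B_{\Lambda'}$. The \'etale $G$-cover $A\times Z\to Y$ lifts to an \'etale $G$-cover $\widetilde Y'\to\widetilde Y$. Let $q\colon A\times Z\to A$ be the projection. We have $q_{\ast}\oO=\oO_A$ and $R^1q_{\ast}\oO=0$. Hence
$$N\longmapsto q_{\ast}(N\otimes_R\oO_{\widetilde Y'})$$
is exact on finite $R$-modules. It follows that $q_{\ast}\oO_{\widetilde Y'}$ is the structure sheaf of a flat lift $\widetilde A$ of $A$, and $G$ acts on $\widetilde A$.

Choose a section lifting the origin. By~\cite[Proposition 6.15]{GIT}, $\widetilde A$ is an Abelian scheme. By rigidity~\cite[Section 6.1]{GIT}, each automorphism of it is a group automorphism followed by a translation. Discarding the translations gives an action of $G$ by group automorphisms, which lifts the action on $A$.

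Rigidity also shows that $\End(\widetilde A)\to\End(A)$ is injective. So, by Lemma~\ref{product}(3), the map $\ZZ[G]\to\End(\widetilde A)$ factors through $\Gamma$. By Lemma~\ref{product}(2), the module $M=\Lie(\widetilde A)$ satisfies the hypothesis of Lemma~\ref{lattice}. Therefore $p=0$ in $R$. \eop

\begin{rmk}\label{sharp}
The variety $X$ lifts to $V/\mm^3$, and $Y$ does not. For odd $p$, Proposition~\ref{positive}(a) rules out such an example over any ring with $\mm^2=0$. Applied to $W/p^2$, it also shows that $V$ cannot be replaced by $W$ in Theorem~\ref{counter}(1).
\end{rmk}

\subsection*{Lifting over the Witt ring}

In the last example the order of $G$ is prime to $p$, and the obstruction is to algebraization. When $G$ has order five, the variety $B$ below is of the kind studied by Chai, Conrad and Oort~\cite{CCO}: an Abelian surface whose complex multiplication does not lift.

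\medskip
\noindent\textit{Proof of Theorem~\ref{counter}(2)}. Choose a divisor $c>2$ of $p^2+1$, taking $c=5$ if $p\equiv\pm2\pmod5$. Let $\zeta$ be a root of unity of order $c$, and write $[\QQ(\zeta):\QQ]=2n$. The field $\QQ(\zeta)$ is totally complex and has local degree four at $p$. So it splits $H$, and it embeds in $M_n(H)$. Put $G=\langle\zeta\rangle$, choose a $G$-lattice $\Lambda$ spanning $H^n$, and put $B=B_{\Lambda}$, $L=L_{\Lambda}$.

The eigenvalues of $\zeta$ on $L$ are primitive $c$-th roots of unity. Since $L$ is defined over $\FF_{p^2}$, they are stable, with multiplicities, under $x\mapsto x^{p^2}=x^{-1}$. Thus
\begin{equation}\label{selfdual}
L\cong L^{\ast},\qquad\dim L=n,\qquad\det L=1.
\end{equation}
Let $\widetilde Z$ be an elliptic curve over $W$, with closed fiber $Z$. Let $\zeta$ act on it by translation by a point of order $c$. Define $X$ and $Y$ by (\ref{XY}), with $B_1=\hat B$ and $B_2=B$. They have dimension $2n+1$. Their canonical bundles are trivial by (\ref{lie}) and (\ref{selfdual}).

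We first lift $X$. Let $\lambda_0$ be a $G$-invariant polarization of $A=\hat B\times B$. The Poincar\'e bundle defines a $G$-equivariant symmetric isomorphism $\rho\colon A\to\hat A$. For large $N$, the map $\lambda=\rho+pN\lambda_0$ is a $G$-invariant polarization. It agrees with $\rho$ on $A[p]$, so its degree is prime to $p$.

Deformations of such a polarized Abelian variety are unobstructed~\cite[Theorem 2.4.1]{Oo}, and they have no non-trivial automorphisms. Given an equivariant lift over $W/p^m$, its lifts to $W/p^{m+1}$ form an affine space over $k$ on which $G$ acts. Averaging gives a fixed point, because $p\nmid c$. So $(A,\lambda)$ has an equivariant formal lift over $W$. By Grothendieck's existence theorem it comes from a projective Abelian scheme $\widetilde A$ with an action of $G$. Then $(\widetilde A\times_W\widetilde Z)/G$ is a smooth projective lift of $X$.

Suppose that $Y$ has a smooth proper lift $\widetilde Y$ over a ring $R$ as in the statement. After completing $R$, passing to a one-dimensional quotient domain in which $p\neq0$, and normalizing, we may assume that $R$ is a discrete valuation ring finite over $W$. The cover $\hat B\times\hat B\times Z\to Y$ lifts to an \'etale $G$-cover $\widetilde Y'\to\widetilde Y$.

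Over each Artin quotient of $R$, the scheme $\widetilde Y'$ is an Abelian scheme. So its $H^1(\oO)$ is free and commutes with base change. By the theorem on formal functions, $H^1(\widetilde Y',\oO)$ is a free $R$-module with reduction
$$H^1(\hat B\times\hat B\times Z,\oO)\cong L\oplus L\oplus k.$$
Embed $R$ in $\CC$. By the Hodge decomposition, the eigenvalues of $\zeta$ on $H^1(\widetilde Y'_{\CC},\CC)$ are those on $H^1(\widetilde Y',\oO)$ together with their inverses. By (\ref{selfdual}), at least one and at most $n$ of the $2n$ primitive $c$-th roots of unity occur among them. But $\zeta$ preserves $H^1(\widetilde Y'_{\CC},\QQ)$, so its characteristic polynomial has rational coefficients. This contradicts the irreducibility of the cyclotomic polynomial. \eop

\end{document}
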